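\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\vep}{\varepsilon}
\newcommand{\sys}{\operatorname{sys}}

\begin{document}

\title[Unique ergodicity along curves with non-zero twist]
{Unique ergodicity along curves with non-zero twist and application to billiards bounded by confocal conics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The phase space of a billiard bounded by arcs of confocal conics is a union of invariant surfaces indexed by caustics. Fr\k{a}czek proved that on nibbled ellipses the flow on these surfaces is uniquely ergodic for almost every caustic. We prove this for every table bounded by finitely many confocal arcs. The main tool is a criterion for curves of translation surfaces in which the positivity hypothesis of Minsky and Weiss, a condition on all invariant measures, is replaced by the non-vanishing of one intersection number. For nibbled ellipses we also show that the exceptional caustics form a set of Hausdorff dimension at most $1/2$, and of dimension exactly $1/2$ for an explicit open dense set of tables.
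\end{abstract}
\maketitle

\section{Billiards on tables bounded by confocal conics}

Fix $0<b<a$ and consider the conics
\[\mathcal C_\lambda:\quad \frac{x^2}{a-\lambda}+\frac{y^2}{b-\lambda}=1,\qquad \lambda\le a,\]
where $\mathcal C_b$ and $\mathcal C_a$ are understood as the two axes. Every point lies on conics $\mathcal C_{\lambda_1}$, $\mathcal C_{\lambda_2}$ with $\lambda_2\le b\le\lambda_1\le a$, and $(\lambda_1,\lambda_2)$ are coordinates in each quadrant.

A \emph{confocal table} is a bounded connected open set $\mathcal D\subset\R^2$ whose boundary is a finite union of closed arcs of these conics. It may have holes and two-sided barriers. Billiards of this kind were introduced by Dragovi\'c and Radnovi\'c \cite{DR}. Orbits that hit an end of a boundary arc are discarded. All segments of an orbit lie on lines tangent to one conic $\mathcal C_s$, its caustic. Let $\mathcal S_s$ be the part of the phase space with caustic $\mathcal C_s$, incoming and reflected vectors being identified. Denote by $\mathcal N(\mathcal D)$ the set of $s$ for which the billiard flow on some connected component of $\mathcal S_s$ is not \emph{uniquely ergodic}, that is, has more than one invariant probability measure.

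Zorich asked whether almost every caustic gives a uniquely ergodic flow, see \cite{FSU,Fr}. Our main result answers this for the whole class of tables.

\begin{theorem}\label{thm:main}
For every confocal table $\mathcal D$ the set $\mathcal N(\mathcal D)$ has Lebesgue measure zero. More precisely, there is an open set $O\subset(-\infty,a)$ of full measure such that $\dim_H(\mathcal N(\mathcal D)\cap O)\le 1/2$.
\end{theorem}

A \emph{nibbled ellipse} \cite{Fr} is a confocal table which has no boundary arcs on the axes and whose closure meets each quadrant $Q$ in a staircase
\[\bigcup_{i=1}^{k}\{\lambda_1\ge\alpha_i,\ \lambda_2\ge\beta_i\},\qquad
a>\alpha_1>\dots>\alpha_k=b>\beta_k>\dots>\beta_1\ge0 .\]
The data $k$, $\alpha_i=\alpha_i^Q$, $\beta_i=\beta_i^Q$ depend on $Q$. Put $\alpha^*=\max_Q\alpha_1^Q$. Then $\alpha^*>b$ unless the table is an ellipse. A \emph{symmetry} of $\mathcal D$ is a map $(x,y)\mapsto(\pm x,\pm y)$ preserving $\mathcal D$.

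\begin{theorem}\label{thm:dim}
For every nibbled ellipse $\mathcal D$ we have $\dim_H\mathcal N(\mathcal D)\le1/2$. If $\alpha^*>b$ and the symmetries of $\mathcal D$ act transitively on the quadrants with $\alpha_1^Q=\alpha^*$, then
\[\dim_H\mathcal N(\mathcal D)=1/2.\]
\end{theorem}

The transitivity condition holds when the maximum is attained in one quadrant only, which is an open and dense condition on the parameters. It also holds for all tables symmetric in both axes.

\smallskip
The equality $|\mathcal N(\mathcal D)|=0$ was proved by Fr\k{a}czek, Shi and Ulcigrai \cite{FSU} for an ellipse with a barrier on the minor axis, and by Fr\k{a}czek \cite[Theorem 1.1]{Fr} for nibbled ellipses. The proof in \cite{Fr} verifies a positivity condition of Minsky and Weiss \cite{MW2}, and this is where the staircase shape is used. On a general table some pieces of orbits travel between a wall and the caustic while others travel between two walls, and their contributions can have opposite signs. We show that positivity nevertheless holds almost everywhere, for a reason unrelated to billiards (Theorem~\ref{thm:curves}).

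Two questions remain open here. We do not bound the dimension of the part of $\mathcal N(\mathcal D)$ outside $O$ for general tables, and we do not decide whether the transitivity condition in Theorem~\ref{thm:dim} can be dropped.

\subsection{Change of variables}\label{sec:change}
We use the flat coordinates of \cite{DR}, see also \cite[Section 1.1]{Fr}. Let $\Lambda$ be the finite set consisting of $a$, $b$, the parameters of the boundary arcs and the coordinates of their ends. The conics $\mathcal C_\lambda$, $\lambda\in\Lambda$, cut $\mathcal D$ into cells. Each cell lies in a quadrant and has the form $I_1\times I_2$, where $I_1\subset(b,a)$ and $I_2\subset(-\infty,b)$ are bounded components of $\R\setminus\Lambda$.

Let $J$ be a bounded component of $\R\setminus\Lambda$ and $s\in J$. (For $s<\min\Lambda$ the set $\mathcal S_s$ is empty.) Orbits in $\mathcal S_s$ stay in the region $\lambda_2\le s\le\lambda_1$. Over a point of a cell with $\lambda_2<s<\lambda_1$ there are four vectors of $\mathcal S_s$, distinguished by the signs of $\dot\lambda_1$ and $\dot\lambda_2$. Put
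\[e(\lambda,s)=|(a-\lambda)(b-\lambda)(s-\lambda)|^{-1/2}\]
and define coordinates by $dX=\pm e(\lambda_1,s)\,d\lambda_1$ and $dY=\pm e(\lambda_2,s)\,d\lambda_2$, with signs chosen so that $X$ and $Y$ increase with time. Jacobi's equations of motion read
\[dX=dY=\frac{2\,dt}{\lambda_1-\lambda_2}.\]
Thus an accessible cell together with a choice of signs is a rectangle $R$ with sides
\[X_R(s)=\int_{I_1\cap(s,\infty)}e(\lambda,s)\,d\lambda,\qquad Y_R(s)=\int_{I_2\cap(-\infty,s)}e(\lambda,s)\,d\lambda,\]
crossed by the orbits with slope one. An orbit leaves $R$ by entering another cell, by reflecting, or by touching the caustic. In each case a right side is glued by a translation to a left side, or a top side to a bottom side, in a pattern which does not depend on $s\in J$.

Hence each component of $\mathcal S_s$, completed by the corners, is a compact translation surface $M_s$ depending analytically on $s\in J$. We use the charts $(X-Y,Y)$, in which the orbits are vertical. The billiard flow is a time change of the vertical flow by the continuous function $(\lambda_1-\lambda_2)/2\ge|s-b|/2$. So one of these flows is uniquely ergodic if and only if the other is.

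\section{Translation surfaces}

Let $M$ be a closed surface of genus at least two. We consider translation structures $\omega$ on $M$ in a fixed stratum, with set of zeros $\Sigma$; see \cite{Yo} for background. The classes of $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$ in $H^1(M,\Sigma;\R)$ are local coordinates, called periods. Write
\[g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad h_\sigma=\begin{pmatrix}1&\sigma\\0&1\end{pmatrix},\]
and let $\sys(\omega)$ be the length of the shortest saddle connection. A surface is \emph{recurrent} if $\sys(g_t\omega)$ does not tend to $0$ as $t\to+\infty$. By Masur's criterion \cite{Ma}, the vertical flow on a recurrent surface is uniquely ergodic. If there is no vertical saddle connection, the vertical flow is minimal. The symbols $\lesssim$, $\gtrsim$ denote inequalities up to positive constant factors.

Let $s\mapsto\omega(s)$ be a $C^2$ curve, let $x(s)\in H^1(M,\Sigma;\R)$ be the class of $\operatorname{Re}\omega(s)$, and put $x_\gamma(s)=\langle x(s),\gamma\rangle$. Denote by $Z$ the set of $s$ for which $\omega(s)$ has a vertical saddle connection.

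\begin{definition}
The \emph{twist} of the curve is $\tau(s)=\int_M x(s)\wedge x'(s)$. A parameter $s\notin Z$ is \emph{definite} if $x'(s)$ has the same non-zero sign on the asymptotic cycles of all invariant probability measures of the vertical flow.
\end{definition}

Up to a non-zero factor, $\tau(s)$ is the value of $x'(s)$ on the asymptotic cycle of the area measure. So definite parameters have non-zero twist. Part (a) of the next theorem is the converse almost everywhere.

\begin{theorem}\label{thm:curves}
Let $s\mapsto\omega(s)$ be a $C^2$ curve in a stratum.
\begin{itemize}
\item[(a)] Almost every $s\notin Z$ with $\tau(s)\ne0$ is definite.
\item[(b)] Every definite parameter has a neighbourhood in which the vertical flow is uniquely ergodic outside a set of Hausdorff dimension at most $1/2$.
\item[(c)] Suppose that the stratum is $\mathcal H(2)$, that $s_0$ is definite and that $x(s_0)$, $x'(s_0)$, $x''(s_0)$ are linearly independent. Then in every small neighbourhood of $s_0$ the parameters with minimal non-ergodic vertical flow form a set of Hausdorff dimension $1/2$.
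\end{itemize}
In particular, if $|Z|=0$ and $\tau\neq0$ almost everywhere, then the vertical flow on $\omega(s)$ is uniquely ergodic for almost every $s$.
\end{theorem}

Minsky and Weiss \cite{MW2} asked on which curves almost every point is uniquely ergodic. They proved this when almost every parameter is assumed to be definite \cite[Theorem 6.2]{MW2}, and the applications in \cite{Fr,FR,Ru} rest on that assumption. For the rotations of a fixed surface, almost sure unique ergodicity is due to Kerckhoff, Masur and Smillie \cite{KMS} and the bound $1/2$ to Masur \cite{Ma}. The bound is attained on certain surfaces \cite{Ch,CHM}, and on almost every surface in $\mathcal H(2)$ \cite{AC} and in hyperelliptic components \cite{CM}; see \cite{WY} for eigenform loci. Some curvature is needed in (c), because the horocycle of a Veech surface has only countably many exceptional parameters.

\smallskip
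Near a parameter outside $Z$, the surfaces $\omega(s)$ are suspensions of interval exchange transformations with a fixed permutation, whose lengths are values of $x(s)$ on fixed relative cycles \cite{Yo}. Divide the base by its length $L(s)$ to obtain maps $T_s$ of $[0,1)$. On the $j$-th interval $T_s$ is the translation by $t_j(s)=-x_{\gamma_j}(s)/L(s)$, where $\gamma_j$ is the return loop. Let
\begin{equation}\label{eq:F}
F_s=t_j'(s)\quad\text{on the $j$-th interval of }T_s .
\end{equation}
For an invariant measure $\mu$ we have $\int(T_sp-p)\,d\mu(p)=0$. Hence $\int F_s\,d\mu$ is a negative multiple of the value of $x'(s)$ on the corresponding asymptotic cycle. This reduces (a) to a statement about interval exchanges, proved in Section~\ref{sec:iet}. Parts (b) and (c) are proved in Section~\ref{sec:dim}, using the following lift.

\begin{proposition}[Minsky--Weiss]\label{prop:lift}
Let $s_0$ be definite. After reversing the parameter if necessary, there is a $C^1$ curve $q(s)$ in the same stratum, defined near $s_0$, such that $q(s)$ has periods $(x(s),x'(s))$ and the same vertical measured foliation as $\omega(s)$.
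\end{proposition}

\begin{proof}
By \cite[Theorems 1.1 and 1.2]{MW2}, a class which is positive on all cycles carried by a measured foliation is the imaginary part of a translation structure with that vertical foliation. Without saddle connections these cycles are the positive multiples of asymptotic cycles. This gives $q(s_0)$, and period coordinates give $q(s)$. The surfaces $q(s_0)$ and $\omega(s_0)$ suspend the same interval exchange. As its lengths are real periods, so do $q(s)$ and $\omega(s)$ for $s$ near $s_0$.
\end{proof}

\subsection{Nondivergence on surfaces with boundary}
We need a version of the nondivergence estimate of Minsky and Weiss \cite{MW1} which ignores short boundary edges. The proof is an adaptation of theirs, and goes back to \cite{KMS}.

Let $R$ be a compact connected surface with boundary, glued from polygons by translations, with all vertices on the boundary. A saddle connection of $R$ is a straight segment joining two vertices and containing no other. It is \emph{interior} if it is not a boundary edge.

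\begin{lemma}\label{lem:nondiv}
Suppose that triangulations of $R$ have fewer than $m$ edges and that $R$ has area at least $a_0$. Fix $t\in\R$ and a compact interval $I$, and let $l_\gamma(\sigma)$ be the length of $\gamma$ on $g_th_{-\sigma}R$. Assume that $l_\gamma\le\delta$ on $I$ for all boundary edges, and $\max_I l_\gamma\ge1$ for all interior saddle connections. Then
\[|\{\sigma\in I:\ l_\gamma(\sigma)\le\delta\text{ for some interior }\gamma\}|\le C(m,a_0)\,\delta^{1/m}|I|.\]
\end{lemma}

\begin{proof}
Choose $0<c<1$ with $mc^2<a_0$, so that every triangulation has an edge longer than $c$. Put $\rho=(c/\delta)^{1/m}$ and $L_k=\delta\rho^k$. We may assume $\rho\ge4$.

Let $\sigma$ belong to the set in question, and measure lengths on $g_th_{-\sigma}R$. Build a triangulation by repeatedly adding a shortest interior saddle connection which does not cross the earlier ones. The lengths increase from at most $L_0$ to more than $L_m$, so they skip some interval $(L_k,L_{k+1}]$ with $0\le k<m$. Cut along the chosen edges of length at most $L_k$. Some piece $U$ is not a triangle. Since $R$ is connected, $\partial U$ contains one of the cuts, say $\gamma$. The edges of $U$ have length at most $L_k$, and its interior saddle connections are longer than $L_{k+1}$. We claim that
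\begin{equation}\label{eq:isolated}
\text{every saddle connection crossing $\gamma$ is longer than }L_{k+1}/2 .
\end{equation}

All angles of $U$ are at least $\pi$. Otherwise sweep out, from its apex, the triangle spanned by the two edges of a smaller angle. Either we meet another vertex or we reach the third side, and in both cases we find an interior saddle connection of length at most $2L_k$. So the universal cover of $U$ is CAT(0) and its boundary lines are geodesics. A saddle connection crossing $\gamma$ contains a segment $\zeta$ which runs through the interior of $U$ and has both ends on $\partial U$. Prolong $\zeta$ along $\partial U$ to vertices and pull it tight. The resulting chain of saddle connections does not lie in $\partial U$, by uniqueness of geodesics in the cover. Hence $|\zeta|+2L_k>L_{k+1}$, which proves \eqref{eq:isolated}.

Let $\Gamma_k$ be the set of interior $\gamma$ for which $l_\gamma\le L_k$ and \eqref{eq:isolated} hold at some $\sigma_\gamma\in I$. Consider the interval $V_\gamma=\{\sigma\in I:l_\gamma(\sigma)\le L_{k+1}/2\}$. We have $l_\gamma(\sigma)^2=\alpha^2(\sigma-\sigma_0)^2+\beta^2$ with $\alpha>0$, and $l_\gamma$ takes on $I$ values at most $L_k$ and at least $1$. Thus $|V_\gamma|\ge(L_{k+1}/2-L_k)/\alpha$ and
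\[|\{l_\gamma\le L_k\}|\le 2L_k/\alpha\le8|V_\gamma|/\rho.\]
Suppose that $\sigma\in V_\gamma\cap V_{\gamma'}$ and $\sigma_\gamma\le\sigma_{\gamma'}\le\sigma$. Then $\sigma_{\gamma'}\in V_\gamma$, so $\gamma$ does not cross $\gamma'$. The same holds on the other side of $\sigma$. Therefore each $\sigma$ lies in at most $2m$ of the intervals $V_\gamma$, $\gamma\in\Gamma_k$. Summing over $\gamma$ and $k$ gives the bound $16m^2|I|/\rho$.
\end{proof}

\section{Smooth curves of interval exchange transformations}\label{sec:iet}

Let $T_s$, with $s$ in a compact interval, be exchanges of $d$ subintervals of $[0,1)$ with a fixed permutation and lengths of class $C^2$. Define $F_s$ by \eqref{eq:F}, and write $F^{(k)}=\sum_{i<k}F\circ T^i$. The ends of the exchanged intervals are called \emph{singular points}.

\begin{theorem}\label{thm:iet}
For almost every $s$ such that $T_s$ is minimal and $\int_0^1F_s>0$, we have $\int F_s\,d\mu>0$ for every $T_s$-invariant probability measure $\mu$.
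\end{theorem}

We will follow towers of definite measure on which $F$ has positive average. If they do not account for every orbit, their return map has narrow gaps. At the scale of the widest gap, Lemma~\ref{lem:nondiv} produces new such towers, for a nearby parameter, which separate one more singular point from the others. This can happen at most $d$ times.

Since the translation lengths and singular points have bounded derivatives, there is a constant $C_0$ with the following two properties. The second follows from the first by exchanging $s$ and $s'$. Let $r>C_0(k+1)|s'-s|$.
\begin{itemize}
\item[(P1)] If $p,T_sp,\dots,T_s^kp$ are at distance at least $r$ from the singular points, then for $i\le k$ the points $T_s^ip$ and $T_{s'}^ip$ are $r$-close and interior to corresponding exchanged intervals, and
\[T_{s'}^kp=T_s^kp+(s'-s)F_s^{(k)}(p)+O(k|s'-s|^2).\]
\item[(P2)] If the $T_s$-orbit of $p$ hits a singular point within $k$ steps, then so does the $T_{s'}$-orbit of some point within distance $r$ of $p$.
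\end{itemize}

\subsection{Towers}
Suppose that Theorem~\ref{thm:iet} is false. Let $\bar F_s$ be the $L^1$ limit of $F_s^{(k)}/k$. By Egorov's theorem there is a set $E_0$ of positive measure, consisting of counterexamples, on which $\|F_s^{(k)}/k-\bar F_s\|_1\to0$ uniformly. By the theorems of Lebesgue and Egorov there are sets $E_0\supset E_1\supset E_2\supset\cdots$ of positive measure with
\begin{equation}\label{eq:density}
\lim_{r\to0}\ \inf_{s\in E_{k+1}}\frac{|E_k\cap[s-r,s+r]|}{2r}=1 .
\end{equation}

We work with sequences of parameters $s_n$ and integers $N=N_n\to\infty$. We omit the index $n$ from other objects, and pass to subsequences without comment. Implied constants do not depend on $n$. An open interval $B$ is the base of a \emph{tower} of height $H$ if $B,TB,\dots,T^{H-1}B$ are disjoint intervals without singular points.

\begin{lemma}\label{lem:linear}
Let $s_n\in E_0$, and let $B$ be the base of a tower of height $H$ for $T_{s_n}$, with $|B|\gtrsim1/N$. Then $H\lesssim N$, and there are numbers $c_n$ such that $F^{(l)}=c_nl+o(N)$ on $B$, uniformly in $0\le l\le H$.
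\end{lemma}

\begin{proof}
Clearly $H|B|\le1$. Let $c_n$ be the mean over $B$ of the invariant function $\bar F$. The function $F^{(l)}$ is constant on $B$, and differs by $O(k)$ from the $l$-th Birkhoff sum of $F^{(k)}/k$. Averaging over $B$ and using disjointness of the levels, we get
\[|F^{(l)}-c_nl|\le O(k)+|B|^{-1}\|F^{(k)}/k-\bar F\|_1 .\]
Divide by $N$, let $n\to\infty$ and then $k\to\infty$.
\end{proof}

For an interval $K$, denote by $\alpha K$ the concentric interval of length $\alpha|K|$.

\begin{definition}
An \emph{admissible sequence in $E_k$} consists of $s_n\in E_k$, $N\to\infty$ and a fixed positive number of open intervals $K_i$, depending on $n$, such that for $T=T_{s_n}$:
\begin{itemize}
\item all the sets $T^jK_i$, $|j|\le N$, are disjoint intervals without singular points;
\item $|K_i|\gtrsim1/N$, and $F^{(2N)}\gtrsim N$ on $T^{-N}K_i$.
\end{itemize}
Its \emph{order} is the number of $i$ such that the orbit of some point of $\frac14K_i$ hits a singular point within $2N$ steps.
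\end{definition}

By disjointness, different intervals $K_i$ hit different singular points. So the order is at most $d$. Note also that
\begin{equation}\label{eq:speed}
\liminf c_n>0\quad\text{in Lemma~\ref{lem:linear}, if $B\subset K_i$ and $H\ge N$.}
\end{equation}
Indeed, the tower over $B$ shares $N$ levels with the tower over $T^{-N}K_i$, to which the lemma also applies.

\begin{lemma}\label{lem:start}
There is an admissible sequence in every $E_k$.
\end{lemma}

\begin{proof}
Fix $s\in E_k$ and induce on shrinking intervals. By minimality, a bounded number of towers, with heights tending to infinity, cover $[0,1)$ up to finitely many points. As $\int F_s>0$, one of them satisfies $|B|F^{(H)}\gtrsim1$. Hence $|B|\gtrsim1/H$ and $F^{(H)}\gtrsim H$. Take $N=\lfloor(H-1)/2\rfloor$ and $K_1=T^NB$.
\end{proof}

\subsection{Limits of return maps}
Let $K$ be a finite union of open intervals. Call the singular points and the points of $\partial K$ \emph{marked}. The \emph{itinerary} of $p\in K$ is the list of intervals between consecutive marked points which its orbit visits, up to and including the first return to $K$. The points with a given itinerary form an open interval, on which the return map is a translation. These \emph{return intervals} cover $K$ up to finitely many points. Each of their ends inside $K$ is the first point of $K$ on the backward orbit of a marked point, so their number is bounded.

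We will use sets $K$ which, after each component is magnified $N$ times, do not depend on $n$. From now on all distances in $K$ are measured after this magnification. Along a subsequence, some return intervals converge to non-degenerate intervals and the rest shrink to points. The former, and their itineraries, are called \emph{wide}. The return maps converge to an exchange $S$ of the limit intervals, the \emph{limit exchange}.

The ends of the limit intervals which lie inside $K$ are \emph{domain cuts}. The ends of their images which lie inside $K$ are \emph{range cuts}. A \emph{connection} is a relation $S^ip=p'$ with $i\ge0$, $p$ a range cut and $p'$ a domain cut. For finite $n$, a \emph{gap} is a component of the complement in $K$ of the wide intervals; it may be a single point. \emph{Range gaps} are defined in the same way from their images.

\begin{lemma}\label{lem:generic}
Suppose that there is an admissible sequence of order $m$ in $E_{k+1}$. Then there are new parameters $s_n\in E_k$ and sets $K^*$ as above such that:
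\begin{itemize}
\item[$(i)$] all return times to $K^*$ exceed $2N$; the return time $H_j$ of the $j$-th wide interval is $O(N)$, and $z_j=F^{(H_j)}/N$ has a positive limit;
\item[$(ii)$] the limit exchange has no connection;
\item[$(iii)$] no gap or range gap is adjacent to $\partial K^*$, and both ends of each gap of positive length hit a singular point within $O(N)$ steps;
\item[$(iv)$] in $m$ different components of $K^*$ there is a point of a gap which hits a singular point within $2N$ steps.
\end{itemize}
\end{lemma}

\begin{proof}
Consider the parameters $s_n+\sigma N^{-2}$ with $|\sigma|<\sigma_0$, where $\sigma_0$ is a small constant. By (P1), the intervals $\frac34K_i$ satisfy both conditions in the definition of admissibility for all these parameters. By (P2), $m$ of the intervals $\frac13K_i$ contain a point which hits a singular point within $2N$ steps. Let $K$ be a union of intervals of constant magnified length, one between $\frac12K_i$ and $\frac34K_i$ for each $i$. All return times to $K$ exceed $2N$.

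Choose $\sigma_*$ and a subsequence for which the number of wide itineraries is as large as possible. The left end of the interval with a given itinerary of length $H$ is $\max_{0\le l\le H}\psi_l(\sigma)$. Here $\psi_l$ is the point which the first $l$ translations of the itinerary carry to the left end of the $l$-th listed interval. We have
\[\psi_l'=-F^{(l)}/N+O(1/N),\]
and the return translation has derivative $F^{(H)}/N$. The right end is a minimum of similar functions. So for wide itineraries all these functions are uniformly Lipschitz. The itineraries therefore remain wide on an interval $U\ni\sigma_*$, and we may assume that their ends and translations converge uniformly on $U$. By maximality the limit intervals fill $K$ for every $\sigma\in U$. They define limit exchanges $S_\sigma$.

By \eqref{eq:density}, for large $n$ some $\sigma\in U$ gives a parameter in $E_0$. Sums of $F$ along a fixed itinerary change only by $O(1/N)$ on $U$. Hence Lemma~\ref{lem:linear} and \eqref{eq:speed} give $F^{(l)}=c_nl+o(N)$, with $c_n\gtrsim1$, along each wide itinerary. This has three consequences for $S_\sigma$.
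\begin{itemize}
\item Its translations strictly increase with $\sigma$.
\item Its domain cuts strictly decrease. Indeed, the first $N$ images of a component of $K$ contain no marked points, so at a left end lying inside $K$ the maximum is attained only for $l>N$.
\item Its range cuts do not decrease, because $F^{(H)}-F^{(l)}\ge-o(N)$.
\end{itemize}
Thus each combinatorial type of connection or periodic orbit occurs for at most one $\sigma$. Fix $\sigma\in U$ such that $S=S_\sigma$ has neither. By \eqref{eq:density} there are $\sigma_n\to\sigma$ with $s_n+\sigma_nN^{-2}\in E_k$. These are the new parameters.

Shrink each component of $K$ slightly to get $K^*$. Choose the points of $\partial K^*$ on distinct two-sided infinite $S$-orbits which avoid all cuts; this excludes only countably many choices. Then $(iv)$ is clear, and $(i)$ follows from Lemma~\ref{lem:linear} and \eqref{eq:speed}.

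A range cut for $K^*$ lies on the forward $S$-orbit of a range cut of $S$ or of a point of $\partial K^*$. The forward $S$-orbit of a domain cut for $K^*$ meets a domain cut of $S$ or a point of $\partial K^*$. By our choices this proves $(ii)$.

Finally, let $p\in\partial K^*$. A one-sided neighbourhood of $p$ returns to $K^*$ under $S$, in forward and in backward time. So $p$ returns to the closure of $K^*$, and hence to $K^*$. For large $n$, a neighbourhood of $p$ of fixed size is therefore carried rigidly into $K^*$ by forward and by backward iterates of $T$, without meeting another marked point. It follows that no gap or range gap is adjacent to $p$, and that the first point of $K^*$ on the backward orbit of $p$ is a common end of two wide intervals. An end of a gap of positive length follows the adjacent wide itinerary until it hits a marked point. By what we have just shown, that point is singular. This proves $(iii)$.
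\end{proof}

\subsection{Passing to the scale of the gaps}

\begin{lemma}\label{lem:growth}
If there is an admissible sequence of order $m$ in $E_{k+2}$, then there is one of order $m+1$ in $E_k$.
\end{lemma}

\begin{proof}
Take $s_n\in E_{k+1}$ and $K^*$ from Lemma~\ref{lem:generic}. Let $I_1,\dots,I_r$ be the wide intervals, $\Delta_j$ their return translations, and $w$ the total length of the gaps. It is also the total length of the range gaps, and $w\to0$.

If $w=0$, then by minimality the towers over the $I_j$ cover $[0,1)$ up to a finite set. Then $\int F\,d\mu=\sum_j\mu(I_j)Nz_j>0$ for every invariant probability measure $\mu$, contrary to $s_n\in E_0$. So $w>0$ for large $n$.

Some gap has length at least $w/r$. Taking its two ends together with the points in $(iv)$ from other components, we obtain points $y_0,\dots,y_m$ in gaps, at mutual distances at least $w/r$, each of which hits a singular point within $O(N)$ steps. Let $U_i$ be the open interval with centre $y_i$ and length $w/r$.

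Fix a small constant $\vartheta>0$ and consider $s'=s_n+\sigma N^{-2}$ with $0\le\sigma\le\vartheta w$. We choose $\vartheta$ so that $\sigma z_j\le w$, the ends of the wide intervals and of their images move by at most $w$, and some point of each $\frac14U_i$ hits a singular point within $O(N)$ steps of $T_{s'}$. The last property comes from (P2). The return translations of $T_{s'}$ are
\begin{equation}\label{eq:translation}
\Delta_j+\sigma z_j+O(w^2N^{-2}).
\end{equation}

\emph{Step 1: an auxiliary surface.} Take the rectangles $\bar I_j\times[0,z_j]$. Identify the bottom of the $j$-th one with $\bar I_j$ and its top with $\bar I_j+\Delta_j$, and glue tops to bottoms where they overlap. By $(ii)$ and $(iii)$, for large $n$ every gap lies well inside a top, every range gap lies well inside a bottom, and at each point of $\partial K^*$ two vertical sides continue each other. We obtain a surface $R$ whose boundary consists of the vertical sides, the gaps and the range gaps. Its vertices are the corners of the rectangles. Its components have bounded complexity and area $\gtrsim1$.

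We claim that, for each $Y_0$, all interior saddle connections of $R$ with holonomy $(X,Y)$ and $0\le Y\le Y_0$ satisfy $|X|\gtrsim1$. Otherwise $X\to0$ along a subsequence. If $Y=0$, then a range cut equals a domain cut, contrary to $(ii)$. If $Y>0$, we may assume that the saddle connections cross a fixed sequence of rectangles and converge to a vertical path. A maximal run of consecutive rectangles which this path crosses through their interiors would lead from a range cut to a domain cut. So the path follows vertical sides throughout. By $(ii)$, consecutive sides meet only at points of $\partial K^*$. The saddle connection thus joins two points of one straight piece of $\partial R$ and is not interior. This proves the claim.

\emph{Step 2: the choice of $\sigma$.} Let $\delta>0$ be a small constant and $e^t=\delta/(20w)$. For large $n$ the hypotheses of Lemma~\ref{lem:nondiv} hold on $I=[0,\vartheta w]$ for each component of $R$. Indeed, boundary edges have length at most $\delta/20+o(1)$. If $Y\ge40/(\vartheta\delta)$, then $e^t(X-\sigma Y)$ varies by at least $2$ on $I$. For the remaining interior saddle connections $e^t|X-\sigma Y|\to\infty$, by Step 1.

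Take $\delta$ so small that the exceptional sets fill less than half of $I$. By \eqref{eq:density} we can choose $\sigma\in I$ such that $s'\in E_k$ and $R$ has no interior saddle connection with
\begin{equation}\label{eq:box}
|X-\sigma Y|\le10w,\qquad 0\le Y\le\delta^2/(40w).
\end{equation}

\emph{Step 3: backward orbits of the gaps.} Put $n_1=\lfloor\delta^2/(40w\max_jz_j)\rfloor$. From an end $p_0$ of a gap draw the ray in direction $-(\sigma,1)$, and let $p_1,p_2,\dots$ be its successive intersections with $K^*$. Thus $p_{i-1}=p_i+\Delta_j+\sigma z_j$ when the ray crosses the $j$-th rectangle. We claim that $p_1,\dots,p_{n_1}$ exist and are farther than $10w$ from all vertices.

Suppose that this holds for all positive indices smaller than $i$. Then $p_{i-1}$ is in a top side, farther than $10w$ from its ends, and so $p_i$ exists. If $p_i$ is within $10w$ of a vertex, then there is such a vertex on the bottom of the rectangle just crossed. The straight segment from $p_0$ to this vertex stays within horizontal distance $10w$ of the ray, so it crosses the same rectangles. It is an interior saddle connection satisfying \eqref{eq:box}, a contradiction.

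The errors in \eqref{eq:translation} add up to $o(w)$ in $n_1$ steps. Hence, for $i\le n_1$, the $i$-th backward iterate of the return map of $T_{s'}$ translates $(p_0-3w,p_0+3w)$ into $(p_i-4w,p_i+4w)$, using wide itineraries only. For $i\ge1$ the latter interval misses $U_0,\dots,U_m$, since each of these lies within $3w$ of an end of a gap.

Put $N'=Nn_1$. As return times exceed $2N$, the sets $T_{s'}^{-j}U_i$, $0\le j\le2N'$, $0\le i\le m$, are disjoint intervals without singular points. Their unmagnified length is $w/(rN)\gtrsim1/N'$. Apart from $O(N)$ steps, they follow complete wide itineraries, so by $(i)$ the sum of $F_{s'}$ along them is $\gtrsim N'$. Thus the intervals $K_i'=T_{s'}^{-N'}U_i$ form an admissible sequence in $E_k$. Its order is $m+1$, because $N'+O(N)\le2N'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iet} and of Theorem~\ref{thm:curves}(a)]
Start with Lemma~\ref{lem:start} in $E_{2d+2}$ and apply Lemma~\ref{lem:growth} $d+1$ times. This gives an admissible sequence of order greater than $d$, which is impossible. Theorem~\ref{thm:iet} follows. For Theorem~\ref{thm:curves}(a), cover the complement of $Z$ by countably many intervals on which the description \eqref{eq:F} is valid, and apply Theorem~\ref{thm:iet} with both orientations of the parameter.
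\end{proof}

\section{Hausdorff dimension near a definite parameter}\label{sec:dim}

Let $q(s)$ be the curve of Proposition~\ref{prop:lift}. We restrict it to a compact interval $J$ so short that one triangulation by saddle connections persists on a neighbourhood of $q(J)$. A vertical saddle connection $\gamma$ on $q(s)$ satisfies $x_\gamma(s)=0\ne x_\gamma'(s)$. Hence $Z\cap J$ is countable.

\subsection{The upper bound}
We compare the curve with its tangent horocycles, as in \cite{MW2,FSU}, and use a covering argument of the type used in \cite{AAE}. The input is the following bound of Eskin and Masur \cite[Theorem 5.1]{EM}. Given a stratum and $\delta>0$, there are $L_0,C>0$ such that, for $L<L_0$, a surface $q$ of area one has at most $C(L/\sys q)^{1+\delta}$ saddle connections of length at most $L$. By scaling, the same holds for areas in a compact subset of $(0,\infty)$.

\begin{proof}[Proof of Theorem~\ref{thm:curves}(b)]
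Fix a small $\delta>0$ and put $\beta=1-\delta$. Let $T$ be large, with $e^{2T}$ an integer. The constants $C$ below do not depend on $T$. For $v\in\R^2$, considering the first coordinate alone gives
\[\int_{-1}^1|g_Th_\sigma v|^{-\beta}d\sigma\le Ce^{-\beta T}|v|^{-\beta}.\]
For $|\sigma|\le1$, the shortest saddle connection of $g_Th_\sigma q$ has length at most $4e^{2T}\sys q$ on $q$. Summing over dyadic ranges of lengths, we obtain
\begin{equation}\label{eq:drift}
\int_{-1}^1\sys(g_Th_\sigma q)^{-\beta}d\sigma\le Ce^{-(1-5\delta)T}\sys(q)^{-\beta}
\end{equation}
whenever $\sys q<\vep_T:=L_0e^{-2T}/4$.

The real periods of $q(s+r)$ and $h_rq(s)$ differ by $O(r^2)$, and the imaginary ones by $O(r)$. So the map between them which is affine on each triangle has derivative $\mathrm{Id}+E$, where the first row of $E$ is $O(r^2)$ and the second is $O(r)$. Conjugating by $g_t$, $t\ge0$, we see that $g_tq(s+r)$ and $g_th_rq(s)$ are $2$-bi-Lipschitz equivalent if $|r|\le ce^{-t}$. Their systoles then agree up to a factor $2$.

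Put $f_t(s)=\sys(g_tq(s))^{-\beta}$. Let $t$ be large compared with $T$, and let $I\subset J$ be an interval of length $e^{-2t}$. Since $g_th_r=h_{re^{2t}}g_t$, the function $f_t$ varies on $I$ by a bounded factor. If $\sys(g_tq(s))<\vep_T$ for some $s\in I$, then \eqref{eq:drift} gives
\[\int_If_{t+T}\le Ce^{-(1-5\delta)T}\int_If_t .\]
Every non-recurrent parameter belongs, for all large $n_0$, to the set
\[D=\{s:\ \sys(g_{nT}q(s))<\vep_T\text{ for all }n\ge n_0\}.\]
Apply the last inequality to the intervals of the grids $e^{-2nT}\Z$ which meet $D$, and iterate. As $f_t\gtrsim1$, the number of such intervals of level $n$ is $O\big((Ce^{(1+5\delta)T})^n\big)$. Hence $\dim_HD\le(1+5\delta)/2+(\log C)/(2T)$. Let $T\to\infty$ and $\delta\to0$, and apply Masur's criterion.
\end{proof}

\subsection{The lower bound in $\mathcal H(2)$}
We build a tree of splittings with summable exchanges of area, following the scheme of Masur and Smillie \cite{MS} and Cheung \cite{Ch}. The scheme can stall near Teichm\"uller curves, and the curvature of $x$ is used to get away from them. Shrinking $J$ and taking divided differences, we may assume that
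\begin{equation}\label{eq:three}
\|x(s_1)\wedge x(s_2)\wedge x(s_3)\|\gtrsim|s_1-s_2||s_2-s_3||s_1-s_3|\quad\text{on }J.
\end{equation}
Norms on homology and cohomology are fixed once and for all. The norm of the class of a saddle connection of $q(s)$ is at most a constant times its length.

A \emph{splitting} of a surface in $\mathcal H(2)$ is a decomposition into a parallelogram $P$ with sides $u,v$ and two cylinders $\mathsf C_v$, $\mathsf C_u$. The cylinder $\mathsf C_v$ joins the two sides of $P$ parallel to $v$, and $\mathsf C_u$ joins the other two. Every surface in $\mathcal H(2)$ has a splitting. Indeed, it is the union of a cylinder and a slit torus \cite[Theorem 1.7]{Mc}, and a slit torus is the union of a cylinder and a parallelogram.

Choose saddle connections $\bar u$ and $\bar v$ crossing $\mathsf C_v$ and $\mathsf C_u$ whose holonomies satisfy
\begin{equation}\label{eq:split}
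\bar u=Au+\theta v,\qquad\bar v=\phi u+Bv,\qquad A,B>0,\quad|\theta|,|\phi|\le1/2 .
\end{equation}
The classes $u,v,\bar u,\bar v$ form a basis of $H_1(M,\Z)$ with bounded intersection numbers. If $\vep$ is the area of $P$, then the cylinders have areas $A\vep$ and $B\vep$. A splitting persists along $q(s)$ as long as these three areas stay positive. The cross product of two holonomies is
\begin{equation}\label{eq:W}
W=x_\gamma x'_{\gamma'}-x'_\gamma x_{\gamma'},\qquad\text{and}\qquad W'=x_\gamma x''_{\gamma'}-x''_\gamma x_{\gamma'} .
\end{equation}

\begin{definition}
A \emph{node} of \emph{height} $H$ is a parameter $s$ together with a splitting of $q(s)$ such that $x_u(s)=0$, $|x_u'(s)|=H$ and $|x_v'(s)|\le2H$.
\end{definition}

There is $\kappa>0$ such that nodes with $A,B,\vep,A\vep,B\vep\ge2\kappa$ exist at arbitrarily large heights. To see this, take a recurrent parameter $s$ inside $J$, which exists by the proof of (b), and a limit of surfaces $g_tq(s)$, $t\to\infty$. Split the limit, naming the sides so that the vertical component of $u$ is at least as large in modulus as that of $v$. This gives splittings of $q(s)$ whose basis vectors satisfy $|x_\gamma|\lesssim e^{-t}$ and $\|\gamma\|\lesssim e^t\lesssim|x_u'|$. So $x_u$ has a zero within $O(e^{-2t})$ of $s$, and by \eqref{eq:W} the cross products change by $O(e^{-2t})$ on the way.

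Fix $0<\eta<1/100$, and take as the root such a node of very large height. All nodes used below will satisfy
\begin{equation}\label{eq:standing}
A,\ B,\ A\vep,\ B\vep\ge\kappa,\qquad\vep\ge H^{-\eta^2}.
\end{equation}
In particular $A,B\lesssim H^{\eta^2}$. The \emph{interval} of a node is $[s-R_0H^{-2},s+R_0H^{-2}]$, where $R_0$ is a large constant. By \eqref{eq:split}, the basis vectors satisfy $|x_\gamma(s)|\lesssim1/H$ and $\|\gamma\|\lesssim H/\vep$. So $|W'|\lesssim\vep^{-2}$ on this interval, and $A,B,\theta,\phi,\vep$ vary on it by at most $H^{-3/2}$. In particular the splitting persists there.

\begin{lemma}\label{lem:move}
Let $m,n$ be coprime integers with $3\le|n|\le2H^{4\eta}$ and $\delta:=m+n\theta\in[1/8,1]$. Then there is a node with sides $u_1=mv+n(u+\bar u)$ and $v_1=u$, whose interval lies in that of the given node. Up to errors $O(H^{-1})$, its data satisfy
\begin{gather*}
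\vep_1=\delta\vep,\qquad A_1=\frac B\delta,\qquad B_1=\frac{A+1}{\delta}-1,\\
\theta_1\equiv\phi-\frac{n(A+1)B}{\delta}\pmod 1,\qquad\Big|\frac{H_1}{H}-|n|(A+1)\Big|\le2 .
\end{gather*}
\end{lemma}

\begin{proof}
The union $\mathsf C_v\cup P$ is a torus with lattice $\Z v+\Z(u+\bar u)$ and area $(A+1)\vep$, slit along $u$. The vector $u_1$ is primitive and has holonomy $n(A+1)u+\delta v$. As $0<\delta<A+1$, the closed geodesics parallel to $u_1$ which meet the slit fill a parallelogram of area $\delta\vep$, and the others fill a cylinder. Together with $\mathsf C_u$ this is a new splitting. Writing $\bar v$ in terms of $u$ and $u_1$ gives the stated formulas exactly at $s$.

We have $|x_{u_1}(s)|=\delta\vep/H$, and $x'_{u_1}$ is constant on the old interval up to a factor $1+O(H^{-2})$. So $x_{u_1}$ has a zero within $2\vep H^{-2}$ of $s$. Moving to it changes the formulas by $O(n^2\vep^{-2}H^{-3/2})=O(H^{-1})$. Finally $H_1\ge(1+\kappa)H$, so the intervals are nested if $R_0$ is large.
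\end{proof}

We call this passage a \emph{move}. It is \emph{long} if $H^\eta\le|n|\le10H^\eta$ and $\delta\ge1/2$. A long move satisfies $H^{1+\eta}\le H_1\le H^{1+\eta+2\eta^2}$. We will never make more than three consecutive moves of other kinds. Then \eqref{eq:standing} propagates. Indeed, heights grow at least geometrically, the minimum of the first four quantities decreases only by summable errors, and a move divides $\vep$ by at most $9$.

\begin{lemma}\label{lem:many}
From every node there are $\gtrsim H^\eta/\log H$ long moves leading to nodes whose intervals are at least $H^{-2-3\eta}$ apart.
\end{lemma}

\begin{proof}
For a prime $n\in[H^\eta,10H^\eta]$ choose $m$ with $|m+n\theta|\in[1/2,1]$. If $n$ divides $m$, then $m=0$ and $n|\theta|\in[1/2,1]$. This cannot happen in both ranges $[H^\eta,2H^\eta]$ and $[5H^\eta,10H^\eta]$. Changing the sign of $(m,n)$ when needed, we get $\gtrsim H^\eta/\log H$ long moves. Their heights $H_1$ are comparable. The cross product of two different vectors $u_1$ is at least the area of the torus, hence $\gtrsim1$. By \eqref{eq:W} the zeros of the functions $x_{u_1}$ are $\gtrsim H_1^{-2}$ apart. It remains to keep every $k$-th of them, for a large constant $k$.
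\end{proof}

We call these nodes the \emph{children} of the given one. A node is \emph{integral} if each of the numbers
\[\theta,\qquad\phi,\qquad\rho=(A+1)B,\qquad\tilde\rho=A(B+1)\]
is within $H^{-3\eta}$ of an integer.

\begin{lemma}\label{lem:improve}
From a node which is not integral there is a sequence of at most three moves, the last with $\delta\le1/2$, which multiplies the height by at most $H^{5\eta}$.
\end{lemma}

\begin{proof}
If $|\theta|\ge H^{-4\eta}$, take $m=-1$ and $|n|=\lfloor3/(2|\theta|)\rfloor$ with $n\theta>0$. Then $1/8\le\delta\le1/2$. Otherwise we can make the moves with $m=1$, $|n|\in\{3,4\}$ and $n\theta\le0$. We are done if one or two such moves lead to a node with $|\theta|\ge H^{-4\eta}$.

Suppose that they do not, and write $\approx$ for congruence modulo $1$ up to $O(H^{-4\eta+2\eta^2})$. All these moves have $\delta=1+O(H^{-4\eta})$. By Lemma~\ref{lem:move}, $\phi-n\rho\approx0$ for two consecutive values of $n$. Hence $\rho\approx0$ and $\phi\approx0$. The same argument one move later gives $\rho_1\approx0$, and $\rho_1\approx\tilde\rho$. So the node is integral, a contradiction.
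\end{proof}

Fix an integer $k_1$ with $3\eta(1+\eta)^{k_1}>10$. Call a child of an integral node \emph{bad} if it is the first of $k_1$ integral nodes, each a child of the previous one.

\begin{lemma}\label{lem:bad}
An integral node has at most two bad children.
\end{lemma}

\begin{proof}
The map $(A,B)\mapsto(\rho,\tilde\rho)$ is a diffeomorphism of $(0,\infty)^2$ onto itself, and all partial derivatives of its inverse are at most $1$ in modulus. For an integral node let $\rho_*,\tilde\rho_*$ be the nearest integers, which are positive by \eqref{eq:standing}, and let $(A_*,B_*)$ be their preimage. Define the plane
\[V=\{\xi\in H^1(M,\R):\ \xi(\bar u)=A_*\xi(u),\ \xi(\bar v)=B_*\xi(v)\}.\]
Take $\xi\in V$ which agrees with $x(s)$ on $u$ and $v$. Then $x(s)-\xi$ is $O(\vep H^{-1-3\eta})$ on the basis vectors. A fixed homology class has coordinates $O(H/\vep)$ in this basis, as one sees from its intersection numbers with the basis. Therefore
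\begin{equation}\label{eq:close}
\operatorname{dist}(x(s),V)\lesssim H^{-3\eta}.
\end{equation}

An integral child has the same plane. Indeed, the move has $m=1$ and $\delta=1+O(H^{-2\eta})$. So the two integers are interchanged, and $n\rho/\delta=n\rho_*+o(1)$. The new basis is thus
\[u_1=v+n(u+\bar u),\qquad v_1=u,\qquad\bar u_1=\bar v+n\rho_*u,\qquad\bar v_1=\bar u,\]
and every $\xi\in V$ satisfies $\xi(\bar u_1)=B_*\xi(u_1)$ and $\xi(\bar v_1)=A_*\xi(v_1)$.

Suppose that there are three bad children. Apply \eqref{eq:close} to the last nodes of the three chains. We get three parameters, at least $H^{-3}$ apart, at which $x$ is within $O(H^{-10})$ of the plane $V$. This contradicts \eqref{eq:three}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curves}(c)]
Fix $k_0$ with $(1+\eta)^{k_0}\ge2$. Build a tree from the root by repeating the following cycle. Make $k_0$ long moves, continue with long moves as long as the current node is integral, and then make the moves of Lemma~\ref{lem:improve}. At a long move we branch into all children which are not bad. A cycle has at most $k_0+k_1+3$ moves and multiplies $\vep$ by at most $2/3$. So $\vep$ is summable along every branch.

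Let $s$ be the common point of the intervals of a branch. All splittings of the branch are present on $q(s)$. The $k$-th one consists of a parallelogram $P_k$ and cylinders $\mathsf C_{k-1}$, $\mathsf C_k$. The cylinders have areas bounded below, and
\[\mathsf C_{k-1}\triangle\mathsf C_{k+1}\subset P_k\cup P_{k+1}.\]
Hence $\mathsf C_{2k}$ converges in measure to a set which is neither null nor conull. The horizontal component of the boundary of $\mathsf C_k$ is $O(1/H_k)$, so the limit set is invariant under the vertical flow. Thus the flow is not ergodic. It is minimal for all but countably many $s$.

Let $\nu$ be the measure on these parameters obtained by dividing mass equally at each branching. A long move has at least $H^{\eta-\eta^2}\ge(H_1/H)^{1-3\eta}$ outcomes. In each cycle the final moves increase $\log H$ by at most $10\eta$ times the increase due to the preceding long moves. Therefore a node of height $H$ has mass $\lesssim H^{-(1-13\eta)}$.

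Let $U$ be an interval of positive mass, and take the last node whose interval contains $U\cap\operatorname{supp}\nu$. Then $U$ meets the intervals of two of its children, so $|U|\ge H^{-2-3\eta}$. It follows that
\[\nu(U)\lesssim|U|^{(1-13\eta)/(2+3\eta)}.\]
By the mass distribution principle, letting $\eta\to0$, the dimension is at least $1/2$. Part (b) gives the reverse inequality.
\end{proof}

\section{Unique ergodicity of the billiard flow on $\mathcal S_s$}

Fix a bounded component $J$ of $\R\setminus\Lambda$ and one of the families $M_s$, $s\in J$, of Section~\ref{sec:change}. Write $[f,g]=f'g-fg'$. If the rectangle $R$ is parametrized by $(r_1,r_2)\in[0,1]^2$, then $x(s)$ is represented on it by $X_R\,dr_1-Y_R\,dr_2$. Hence
\begin{equation}\label{eq:twist}
\tau=\sum_R[X_R,Y_R].
\end{equation}

Let $U$ be the one of the intervals $(-\infty,b)$, $(b,a)$ which contains $J$. For $c\in\Lambda$ with $c<s<b$ or $b<s<c$ put
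\[G_c(s)=\Big|\int_c^se(\lambda,s)\,d\lambda\Big|.\]
One side of each rectangle has length $G_c$ or $G_c-G_{c'}$. The other has length $\int_Ie(\lambda,s)\,d\lambda$, where $I$ is a bounded interval on the opposite side of $b$ from $U$. Let $\mathcal P$ be the linear span of the functions of the second kind. They are analytic on $U$.

\begin{lemma}\label{lem:indep}
\begin{itemize}
\item[$(i)$] If $f+\sum_{c\ne a}f_cG_c=0$ on $J$, where $f$ and the $f_c$ are meromorphic on $U$, then $f$ and all $f_c$ vanish.
\item[$(ii)$] If $P\in\mathcal P$ is not zero, then $P/G_c$ is not constant, for every $c$.
\end{itemize}
\end{lemma}

\begin{proof}
For $c\ne a$ the substitution $\lambda=c+r(s-c)$ gives $G_c=|s-c|^{1/2}g_c$, with $g_c$ positive and analytic on $U$. This proves $(ii)$ for $c\ne a$. In $(i)$, continue the identity from $J$ towards the nearest $c$ with $f_c\ne0$. There $f_cG_c$ has half-integer order, while all other terms are meromorphic. This is impossible.

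For $c=a$ we have
\[G_a(s)=\int_0^1\frac{dr}{\sqrt{r(1-r)\big((1-r)(s-b)+r(a-b)\big)}}.\]
Both $G_a$ and $P$ extend analytically to $(b,\infty)$. As $s\to\infty$, the function $\sqrt s\,P(s)$ stays bounded, whereas $\sqrt s\,G_a(s)\to\infty$ by Fatou's lemma. So $P/G_a$ is not a non-zero constant.
\end{proof}

\begin{proposition}\label{prop:billiard}
The twist of $s\mapsto M_s$ has only isolated zeros in $J$. For all but countably many $s\in J$, no vertical segment joins two corners of rectangles.
\end{proposition}

\begin{proof}
Collecting terms in \eqref{eq:twist} and in the formula $\sum_RX_RY_R$ for the area, we find $P_c\in\mathcal P$ such that
\[\pm\tau=\sum_c[G_c,P_c],\qquad\operatorname{area}(M_s)=\sum_cG_cP_c .\]
For $c\ne a$ the bracket $[G_c,P_c]$ is $G_c$ times a meromorphic function on $U$, and $[G_a,P_a]$ is analytic on $U$. If $\tau$ vanishes identically, then by Lemma~\ref{lem:indep}$(i)$ every bracket vanishes, and by $(ii)$ every $P_c$ vanishes. This is absurd, since the area is positive. As $\tau$ is analytic, its zeros are isolated.

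A vertical segment between two corners gives an equation $\sum_cn_cG_c(s)=P(s)$, where $n_c\in\Z$ and $P>0$ is a sum of side lengths from $\mathcal P$. There are countably many such equations. By Lemma~\ref{lem:indep} none is an identity, so each has only isolated solutions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
There are finitely many families $M_s$, so it is enough to find the set $O\cap J$ for one of them. By Proposition~\ref{prop:billiard}, the vertical flow is minimal for all but countably many $s$. If $M_s$ is a torus, it is then uniquely ergodic. In higher genus, Theorem~\ref{thm:curves}(a) shows that almost every $s\in J$ is definite. The union of the neighbourhoods given by Theorem~\ref{thm:curves}(b) is an open set of full measure in $J$. It is covered by countably many of them, so the exceptional parameters in it form a set of dimension at most $1/2$.
\end{proof}

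\begin{proof}[Proof of Theorem~\ref{thm:dim}]
We first show, by the argument of \cite{Fr}, that every $s\in J\setminus Z$ is definite. Consider the functions
\[\ell=\int_{\max(s,b)}^ae\,d\lambda,\qquad\mathbf x=\int_\alpha^ae\,d\lambda,\qquad\mathbf y=\int_\beta^{\min(s,b)}e\,d\lambda,\]
where $\alpha,\beta\in\Lambda$, $\max(s,b)<\alpha<a$ and $\beta<\min(s,b)$. We count $\ell$ among the functions $\mathbf x$. By \cite[Theorem 5.6]{Fr},
\begin{equation}\label{eq:signs}
[\mathbf x,\ell]\le0<[\mathbf y,\ell]\ \text{ if }s<b,\qquad[\mathbf x,\ell]\ge0>[\mathbf y,\ell]\ \text{ if }s>b .
\end{equation}
Along an orbit in a nibbled ellipse, $\lambda_1$ has local maxima only at $a$, and $\lambda_2$ only at $\min(s,b)$. Cut a long generic orbit at these maxima, separately for each coordinate. It follows that the value of $x(\cdot)$ on an asymptotic cycle of $M_s$ is a function
\[f=\sum p_{\mathbf x}\mathbf x-\sum p_{\mathbf y}\mathbf y\]
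with non-negative coefficients, where some $p_{\mathbf y}>0$. Since $f(s)=0$, we have $f'(s)\ell(s)=[f,\ell](s)$. By \eqref{eq:signs} this has a fixed non-zero sign, so $s$ is definite. The set $Z$ is countable by Proposition~\ref{prop:billiard}, and tori are treated as before. Theorem~\ref{thm:curves}(b) now gives $\dim_H\mathcal N(\mathcal D)\le1/2$.

Assume the transitivity condition, and let $J$ have right end $\alpha^*$. For $s\in J$ the accessible region is, in flat coordinates, a rectangle with one notch in each quadrant with $\alpha_1^Q=\alpha^*$. Thus $M_s$ is connected, and its zeros are the reflex corners of the notches, each of angle $6\pi$. The symmetries of $\mathcal D$ act on $M_s$ by translation automorphisms and permute the zeros simply transitively. A non-trivial translation automorphism fixes no regular point, so the action is free. The quotient $\bar M_s$ has a single zero, of angle $6\pi$, and so belongs to $\mathcal H(2)$. All but countably many parameters are definite for this curve too.

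The closed rows and columns of rectangles in $M_s$ project to cycles on $\bar M_s$. A row next to the horizontal axis has length $4G_a$. A row ending at a notch has length $4G_a-2G_{\alpha^*}$ or $4G_a-4G_{\alpha^*}$. The length of a column is a positive element of $\mathcal P$. By Lemma~\ref{lem:indep} these three analytic functions are linearly independent, so their Wronskian has only isolated zeros. Hence Theorem~\ref{thm:curves}(c) applies to $\bar M_s$ at some definite parameter. If the flow on $\bar M_s$ is not ergodic, neither is the flow on $M_s$. Therefore $\dim_H\mathcal N(\mathcal D)\ge1/2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AAE} H.\ Al-Saqban, P.\ Apisa, A.\ Erchenko, O.\ Khalil, S.\ Mirzadeh, C.\ Uyanik, \emph{Exceptional directions for the Teichm\"uller geodesic flow and Hausdorff dimension}, arXiv:1711.10542.

\bibitem{AC} J.\ Athreya, J.\ Chaika, \emph{The Hausdorff dimension of non-uniquely ergodic directions in $\mathcal H(2)$ is almost everywhere $1/2$}, Geom.\ Topol.\ 19 (2015), 3537--3563.

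\bibitem{CM} J.\ Chaika, H.\ Masur, \emph{The set of non-uniquely ergodic $d$-IETs has Hausdorff codimension $1/2$}, arXiv:1801.00770.

\bibitem{Ch} Y.\ Cheung, \emph{Hausdorff dimension of the set of nonergodic directions}, Ann.\ of Math.\ 158 (2003), 661--678.

\bibitem{CHM} Y.\ Cheung, P.\ Hubert, H.\ Masur, \emph{Dichotomy for the Hausdorff dimension of the set of nonergodic directions}, Invent.\ Math.\ 183 (2011), 337--383.

\bibitem{DR} V.\ Dragovi\'c, M.\ Radnovi\'c, \emph{Pseudo-integrable billiards and arithmetic dynamics}, J.\ Mod.\ Dyn.\ 8 (2014), 109--132.

\bibitem{EM} A.\ Eskin, H.\ Masur, \emph{Asymptotic formulas on flat surfaces}, Ergodic Theory Dynam.\ Systems 21 (2001), 443--478.

\bibitem{Fr} K.\ Fr\k{a}czek, \emph{Recurrence for smooth curves in the moduli space and application to the billiard flow on nibbled ellipses}, arXiv:1904.12715.

\bibitem{FR} K.\ Fr\k{a}czek, V.\ Rom-Kedar, \emph{Non-uniform ergodic properties of Hamiltonian flows with impacts}, arXiv:2012.07342.

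\bibitem{FSU} K.\ Fr\k{a}czek, R.\ Shi, C.\ Ulcigrai, \emph{Genericity on curves and applications: pseudo-integrable billiards, Eaton lenses and gap distributions}, J.\ Mod.\ Dyn.\ 12 (2018), 55--122.

\bibitem{KMS} S.\ Kerckhoff, H.\ Masur, J.\ Smillie, \emph{Ergodicity of billiard flows and quadratic differentials}, Ann.\ of Math.\ 124 (1986), 293--311.

\bibitem{Ma} H.\ Masur, \emph{Hausdorff dimension of the set of nonergodic foliations of a quadratic differential}, Duke Math.\ J.\ 66 (1992), 387--442.

\bibitem{MS} H.\ Masur, J.\ Smillie, \emph{Hausdorff dimension of sets of nonergodic measured foliations}, Ann.\ of Math.\ 134 (1991), 455--543.

\bibitem{Mc} C.\ McMullen, \emph{Dynamics of $SL_2(\R)$ over moduli space in genus two}, Ann.\ of Math.\ 165 (2007), 397--456.

\bibitem{MW1} Y.\ Minsky, B.\ Weiss, \emph{Nondivergence of horocyclic flows on moduli space}, J.\ Reine Angew.\ Math.\ 552 (2002), 131--177.

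\bibitem{MW2} Y.\ Minsky, B.\ Weiss, \emph{Cohomology classes represented by measured foliations, and Mahler's question for interval exchanges}, Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.\ 47 (2014), 245--284.

\bibitem{Ru} R.\ R\"uhr, \emph{A convexity criterion for unique ergodicity of interval exchange transformations}, arXiv:1911.05547.

\bibitem{WY} Y.\ Wei, P.\ Yang, \emph{Hausdorff dimension of non-uniquely ergodic directions in eigenform loci}, arXiv:2607.24181.

\bibitem{Yo} J.-C.\ Yoccoz, \emph{Interval exchange maps and translation surfaces}, in: Homogeneous flows, moduli spaces and arithmetic, Clay Math.\ Proc.\ 10, Amer.\ Math.\ Soc., 2010, 1--69.

\end{thebibliography}
\end{document}
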